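\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{Question}{Question}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{define}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator*{\osc}{osc}

\title{Sobolev Extension by Linear Operators\\ for H\"ormander Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_n$ be the horizontal frame of a Carnot group, or any system of H\"ormander vector fields on a compact manifold, and let $Q$ be its homogeneous dimension. For $m\ge1$, $Q<p<\infty$ and an arbitrary set $E$, we construct linear extension operators for the traces on $E$ of the associated Sobolev spaces $L^{m,p}$ and $W^{m,p}$, with norms bounded independently of $E$. When $E$ has $N$ points, the trace seminorm is comparable to the $\ell^p$ norm of $O(N)$ linear functionals. We also obtain nearly optimal linear decompositions in the sum of the Sobolev space and $L^p(d\mu)$. The proof uses no polynomials, and the vector fields need not be equiregular.
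\end{abstract}

\tableofcontents

\section{Introduction}

Let $X_1,\dots,X_n$ be smooth real vector fields on a connected manifold $\M$. Write $\mathcal D^i_x$ for the span at $x$ of their commutators of length at most $i$, with $\mathcal D^0_x=0$. We assume H\"ormander's condition, that $\mathcal D^i_x=T_x\M$ for large $i$, and we work in either of two settings:
\begin{itemize}
\item $\M$ is compact without boundary, and $dx$ is a smooth positive density;
\item $\M$ is a Carnot group, $dx$ is Haar measure, and the $X_i$ are a left-invariant basis of the first layer.
\end{itemize}
The homogeneous dimension is
\[
Q=\max_{x\in\M}Q(x),\qquad Q(x)=\sum_{i\ge0}\big(\dim\M-\dim\mathcal D^i_x\big).
\]

For a word $I=(i_1,\dots,i_l)$, put $|I|=l$ and $X_I=X_{i_1}\cdots X_{i_l}$, acting on distributions. Let $\nabla^mF=(X_IF)_{|I|=m}$. Among the functions with $X_IF\in L^p_{loc}$ for $|I|\le m$, the spaces $L^{m,p}(\M)$ and $W^{m,p}(\M)$ are defined by the finiteness of
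\[
\|F\|_{L^{m,p}}=\|\nabla^mF\|_{L^p},\qquad \|F\|_{W^{m,p}}=\Big(\sum_{|I|\le m}\|X_IF\|_{L^p}^p\Big)^{1/p}.
\]
Throughout, $m\ge1$, $Q<p<\infty$, and $\X$ is either of these spaces. Its elements are continuous. For $E\subset\M$, the space $\X(E)$ of their restrictions to $E$ carries the seminorm
\[
\|f\|_{\X(E)}=\inf\{\|F\|_\X:F|_E=f\}.
\]
Whitney's problem for $\X$ has two parts.

\begin{Question}\label{q1}
Can a nearly optimal extension of $f\in\X(E)$ be chosen to depend linearly on $f$?
\end{Question}

\begin{Question}\label{q2}
For finite $E$, is there a short formula for the order of magnitude of $\|f\|_{\X(E)}$?
\end{Question}

We answer both. A constant is \emph{controlled} if it depends only on $\M$, the vector fields, $dx$, $m$ and $p$.

\begin{THM}\label{thm:ext}
There is a controlled constant $C$ such that every $E\subset\M$ admits a linear map $T:\X(E)\to\X$ with
\[
Tf|_E=f,\qquad \|Tf\|_\X\le C\|f\|_{\X(E)}\qquad(f\in\X(E)).
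\]
\end{THM}

For finite $E$, call a seminorm $M$ on $\R^E$ \emph{$C$-economical} if it has the form
\[
M(f)^p=\sum_{i=1}^l|\lambda_i(f)|^p,\qquad l\le C\cdot\#E,
\]
and there is a family $\Omega$ of linear functionals with two properties. Each $\lambda_i$ is a linear combination of at most $C$ members of $\Omega$, and each value $f(x)$ enters at most $C$ members of $\Omega$. This is a version of the assisted bounded depth of \cite{FIL}. Once its coefficients are known, such a seminorm can be evaluated in $O(\#E)$ operations.

\begin{THM}\label{thm:formula}
There is a controlled constant $C$ such that for every finite $E\subset\M$, some $C$-economical seminorm $M$ satisfies $C^{-1}M(f)\le\|f\|_{\X(E)}\le CM(f)$ for all $f\in\R^E$.
\end{THM}

Both theorems come from a problem in which the constraint $F|_E=f$ is replaced by a penalty. For a Borel measure $\mu$ and a Borel function $f$, set
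\[
\|f\|_{\X+L^p(d\mu)}=\inf_{F\in\X}\big(\|F\|_\X+\|F-f\|_{L^p(d\mu)}\big).
\]

\begin{THM}\label{thm:sum}
Let $\mu$ be a countable sum of finite Borel measures on $\M$. There is a linear map $T:\X+L^p(d\mu)\to\X$ such that
\[
\|Tf\|_\X+\|Tf-f\|_{L^p(d\mu)}\le C\|f\|_{\X+L^p(d\mu)},
\]
where $C$ is controlled. In particular, $C$ does not depend on $\mu$.
\end{THM}

Applied to the measures $t^p\mu$, this says that the couple $(\X,L^p(d\mu))$ is $K$-linearizable, uniformly in $\mu$. Theorem \ref{thm:ext} also has a local form.

\begin{COR}\label{cor:local}
Let $X_1,\dots,X_n$ satisfy H\"ormander's condition in an open set $O\subset\R^\ell$. Let $Y\subset O$ be compact, and let $\max_YQ(x)<p<\infty$. Then each $E\subset Y$ admits a linear extension operator $W^{m,p}(O)|_E\to W^{m,p}(O)$, with norm bounded independently of $E$.
\end{COR}

\subsection{Background}

The subject goes back to H. Whitney \cite{W}. For $C^{m,\omega}(\R^n)$ and $C^m(\R^n)$, the extension problem was solved by C. Fefferman (see \cite{F1,F2}), after work of Y. Brudnyi and P. Shvartsman \cite{BS}, among others. For Sobolev spaces on $\R^n$ with $p>n$, Shvartsman \cite{S1} treated $m=1$, and A. Israel \cite{I} and Shvartsman \cite{S3} treated $m=n=2$. Fefferman, Israel and G. K. Luli \cite{FIL} then answered Questions \ref{q1} and \ref{q2} for all $m$ and $n$. The corresponding theorem for the sum space is due to Shvartsman \cite{S2} for $m=1$, and to M. K. Drake \cite{D} for all $m$.

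On Carnot groups, S. K. Vodop'yanov and I. M. Pupyshev proved Whitney's theorem for prescribed jets \cite{VP1} and described Sobolev traces on Ahlfors regular sets \cite{VP2}. G. Lu \cite{L} extended higher order Sobolev functions from $(\varepsilon,\delta)$-domains. For H\"ormander vector fields, D. Danielli, N. Garofalo and D.-M. Nhieu \cite{DGN} developed a first order trace theory under Ahlfors-type hypotheses. Recently Drake, Israel and S. Zimmerman \cite{DIZ} took up Whitney's problem for smooth functions on Carnot groups.

To our knowledge, Theorems \ref{thm:ext}--\ref{thm:sum} are new for every $m\ge2$, already on the first Heisenberg group. The hypothesis $p>Q$ is the counterpart of the hypothesis $p>n$ in \cite{FIL}: it makes the derivatives of order $m-1$ continuous. We prove nothing for $p\le Q$.

\subsection{Overview of the Proof}

We use Fefferman's scheme \cite{F1} of an induction in which each step is a Calder\'on--Zygmund decomposition. Jets are determined on a bounded-overlap family of \emph{keystone} balls, as in \cite{I,FIL}. From \cite{D} we take the device of running the induction for a penalized functional, stopping where the measure is small, and recovering exact extension from an infinite measure.

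The Euclidean proofs normalize jets by prescribing a set of partial derivatives. In effect, they choose a translation-invariant complement to the space of polynomials that the data cannot detect. Such a complement need not exist in our setting. In the Heisenberg group with coordinates $(x,y,t)$, the polynomials of homogeneous degree at most two that vanish on the $t$-axis have codimension two. A left-invariant space of polynomials that involves $t$, however, has dimension at least three. For general vector fields there are no polynomials to work with, and the dimension of the space of jets varies from point to point.

We therefore induct on a single integer: the dimension of a space $\Phi$ of functions that are almost invisible to the functional. (Directions are counted in a related way in \cite{FS}.) The Hahn--Banach theorem determines the jet of a good solution on each keystone ball, but only modulo $\Phi$. We leave this ambiguity in the local solutions. Instead, we measure how it changes between neighboring balls of consecutive sizes, and subtract the changes one scale at a time; see \eqref{Tdef}. The unknown elements of $\Phi$ telescope. The errors can be summed over all scales because, when $\Phi\ne0$, the balls involved form a sparse family.

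\section{Notation and Preliminary Estimates}

\subsection{Notation}

The letters $c,C$ denote positive controlled constants, and $\lesssim$, $\simeq$ denote inequalities with such constants. Fix $q=(p+Q)/2$, so that $1\le Q<q<p$.

Let $d$ be the Carnot--Carath\'eodory distance. Balls $B=B(x,r)$ are open and have compact closure. Each comes with a designated center and radius, and $AB=B(x,Ar)$. We write $|B|$ for the volume and
\[
\av{g}_{t,B}=\Big(\frac1{|B|}\int_B|g|^t\,dx\Big)^{1/t}.
\]
The reflexive space $W^{m,t}(B)$ consists of the $F$ with $X_IF\in L^t(B)$ for $|I|\le m$.

Let $D$ be the number of words of length less than $m$. The \emph{jet} of $F$ at $y$ is the vector $JF(y)=(X_IF(y))_{|I|<m}\in\R^D$. Define
\[
|\xi|_r=\Big(\sum_{|I|<m}r^{2(|I|-m)}\xi_I^2\Big)^{1/2},\qquad [F]_{B(x,r)}=\sup_{y\in B(x,r)}|JF(y)|_r .
\]
Then
\begin{equation}\label{scale}
(r/R)^m|\xi|_r\le|\xi|_R\le(r/R)|\xi|_r\qquad(r\le R).
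\end{equation}

Until Section \ref{sec:main}, $\mu$ is a fixed finite Borel measure. Put
\[
\E_B(F,f)=\Big(\int_B|\nabla^mF|^p\,dx+\int_B|F-f|^p\,d\mu\Big)^{1/p},\qquad e_B(F,f)=|B|^{-1/p}\E_B(F,f).
\]
These are seminorms in the pair $(F,f)$. We abbreviate $e_B(F,0)$ to $e_B(F)$.

\subsection{Carnot--Carath\'eodory Geometry}

We need three known facts.

\begin{description}
\item[(G1)] If $y\in B(x,R)$ and $r\le R$, then $|B(x,R)|\le C(R/r)^Q|B(y,r)|$.
\item[(G2)] Let $t\in\{q,p\}$, and let $B$ have radius $r$. Every $u\in W^{1,t}(B)$ has a continuous representative, and $\osc_Bu\le Cr\av{\nabla^1u}_{t,B}$.
\item[(G3)] For each ball $B$ of radius $r$ there is $\psi\in C_c^\infty(2B)$ with $0\le\psi\le1$, $\psi=1$ on $B$, and $|X_I\psi|\le Cr^{-|I|}$ for $|I|\le m$.
\end{description}

On a Carnot group, (G1) and (G3) follow by translation and dilation. On a compact manifold, \cite{NSW} shows that for small $r$ the volume $|B(x,r)|$ is comparable to a polynomial in $r$ with nonnegative coefficients continuous in $x$. Its lowest nonzero term has degree $Q(x)$. By compactness the terms of degree greater than $Q$ can be discarded, which gives (G1). The scaled bump functions of \cite{NS}, combined over a cover of $B$ by boundedly many smaller balls, give (G3). In both settings, (G2) is the Morrey inequality that follows from (G1) and Jerison's Poincar\'e inequality \cite{J}; see \cite[Sections 9 and 11]{HK}.

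By (G1), an $r$-separated set has boundedly many points in any ball of radius $Cr$. Also, the uncentered maximal operator $\mathcal M$ is bounded on $L^t$ for $t>1$. If $B'\subset B$ have radii $r'\le r$, then
\begin{equation}\label{subball}
e_{B'}(F,f)\lesssim(r/r')^{Q/p}e_B(F,f).
\end{equation}

Suppose that $\{x_v\}$ is $r$-separated and that the balls $B(x_v,r)$ cover an open set $Y$. Dividing the functions from (G3) by their sum gives smooth $\theta_v\ge0$ on $Y$, each vanishing outside a compact subset of $B(x_v,2r)$, with
\begin{equation}\label{pou}
\sum_v\theta_v=1,\qquad|X_I\theta_v|\lesssim r^{-|I|}\quad(|I|\le m).
\end{equation}

\begin{lem}\label{lem:morrey}
If $t\in\{q,p\}$, $F\in W^{m,t}(B)$, $B$ has radius $r$, and $z\in B$, then
\[
[F]_B\lesssim|JF(z)|_r+\av{\nabla^mF}_{t,B}.
\]
\end{lem}

\begin{proof}
By (G2), $\sup_B|X_IF|\le|X_IF(z)|+Cr\av{\nabla^1X_IF}_{t,B}$ for $|I|<m$. Use downward induction on $|I|$.
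\end{proof}

\subsection{Optimization by Linear Maps}

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item[(a)] A seminorm on $\R^l$ is comparable to the $\ell^p$ norm, and to the $\ell^2$ norm, of $l$ linear functionals. The constants depend only on $l$.
\item[(b)] If $N$ is a seminorm on $Y\oplus\R^l$, there is a linear map $\xi:Y\to\R^l$ with $N(f,\xi(f))\le(l+1)\inf_{\zeta}N(f,\zeta)$.
\item[(c)] Let $t\in\{q,p\}$, $z\in B$ and $r>0$. Let $\|\cdot\|_*$ be a continuous seminorm on $W^{m,t}(B)$ with $\|H\|_*\ge\av{\nabla^mH}_{t,B}$. There is a linear map $L:\R^D\to W^{m,t}(B)$ such that, for every $\xi$, the function $H=L\xi$ minimizes
\begin{equation}\label{minprob}
\|H\|_*+|JH(z)-\xi|_r
\end{equation}
up to the factor $D$.
\end{enumerate}
\end{lem}

We call $L\xi$ the \emph{linear minimizer} of \eqref{minprob}.

\begin{proof}
Given a seminorm $N$ on $\R^l$, take a basis of its kernel together with a lift of an Auerbach basis of the quotient. This yields a basis $(u_i)$ whose coordinate functionals satisfy $|c_i(\xi)|N(u_i)\le N(\xi)$. Part (a) follows.

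For (b), apply this to $N(0,\cdot)$, and keep only the indices with $N(0,u_i)>0$. Extend these $c_i$ to $Y\oplus\R^l$ by the Hahn--Banach theorem, preserving the inequality, and set $\xi(f)=-\sum c_i(f,0)u_i$. For any $\zeta$, the vector $(f,\xi(f))$ differs from $(f,\zeta)-\sum c_i(f,\zeta)(0,u_i)$ by a vector of seminorm zero. This proves (b).

For (c), the infimum $N(\xi)$ of \eqref{minprob} is a seminorm on $\R^D$. It is attained, because the functional is convex and continuous, and is coercive by Lemma \ref{lem:morrey}. Let $Lu_i$ be a minimizer for $\xi=u_i$, and extend linearly.
\end{proof}

\section{Structure of the Proof}

\subsection{The Local Problem}

\begin{define}
A pair of balls $B\subset U$ is \emph{$C$-solvable} if there are a linear map $T:L^p(U,d\mu)\to W^{m,p}(B)$ and a seminorm $M$ on $L^p(U,d\mu)$ such that:
\begin{description}
\item[(S1)] $\E_B(Tf,f)\le CM(f)$ for all $f$;
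\item[(S2)] $M(f)\le C\E_U(F,f)$ for all $f$ and all $F\in W^{m,p}(U)$;
\item[(S3)] if $\mu$ has finite support $E$, then $M$ is $C$-economical on $\R^{E\cap U}$.
\end{description}
We say \emph{solvable} when $C$ is controlled. If $\mu(U)=0$, we always take $T=0$ and $M=0$.
\end{define}

It is enough to verify a weaker form of (S2).

\begin{lem}\label{lem:anchor}
Suppose that $T$ and $M$ satisfy {\rm(S1)}, {\rm(S3)} and
\begin{equation}\label{weak}
M(f)\lesssim\E_U(F,f)+|U|^{1/p}[F]_U\qquad(F\in W^{m,p}(U)),
\end{equation}
with controlled constants. Then $(B,U)$ is solvable.
\end{lem}

\begin{proof}
We may assume $\mu(U)>0$. Write $U=B(x_0,R)$, and let $L\xi$ be the linear minimizer of $\av{\nabla^mH}_{p,U}+|JH(x_0)-\xi|_R$. Apply Lemma \ref{lem:linear}(b) to
\[
N(f,\xi)=M(f-L\xi)+\|\nabla^mL\xi\|_{L^p(U)}.
\]
Set $T'f=L\xi(f)+T(f-L\xi(f))$ and $M'(f)=N(f,\xi(f))$. Then (S1) holds for $T'$ and $M'$.

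Given $F$, take $\xi=JF(x_0)$. Comparing $L\xi$ with $F$ and using Lemma \ref{lem:morrey}, we find
\[
\av{\nabla^mL\xi}_{p,U}+[F-L\xi]_U\lesssim\av{\nabla^mF}_{p,U}.
\]
Now \eqref{weak}, applied to $(F-L\xi,f-L\xi)$, gives $N(f,\xi)\lesssim\E_U(F,f)$. This proves (S2). For (S3), add the $D$ coordinates of $\xi(f)$ to the family $\Omega$, and use Lemma \ref{lem:linear}(a) to replace $M'$ by a comparable economical seminorm.
\end{proof}

Call a ball $U$ of radius $R$ \emph{light} if $R^{mp}\mu(U)\le|U|$.

\begin{lem}\label{lem:light}
If $B\subset U$ and $U$ is light, then $(B,U)$ is solvable.
\end{lem}

\begin{proof}
Take $T=0$ and $M(f)=\|f\|_{L^p(U,d\mu)}$. Since $|F|\le R^m[F]_U$ on $U$, the inequality \eqref{weak} holds. Apply Lemma \ref{lem:anchor}.
\end{proof}

\subsection{The Induction}

Let $\eta\in(0,1)$ be a small controlled constant, to be fixed in Lemma \ref{lem:flat}.

\begin{define}
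A ball $U=B(x_0,R)$ is \emph{$k$-flat} if there is a $k$-dimensional subspace $\Phi\subset W^{m,p}(U)$ such that
\begin{equation}\label{flat}
e_U(\vp)\le\eta\|\vp\|\quad(\vp\in\Phi),\qquad\text{where }\|\vp\|:=|J\vp(x_0)|_R .
\end{equation}
\end{define}

By Lemma \ref{lem:morrey}, $\|\cdot\|$ is a Euclidean norm on $\Phi$. In particular $k\le D$.

\begin{lem}[Main Lemma for $k$]\label{lem:main}
Let $0\le k\le D+1$. There is a controlled constant $A_k\in\{1,2,4,\dots\}$ such that $(B,A_kB)$ is solvable whenever $A_kB$ is $k$-flat.
\end{lem}

We argue by downward induction on $k$. The base case $k=D+1$ is vacuous, with $A_{D+1}=1$. Every ball is $0$-flat, so the case $k=0$ applies to all balls.

\subsection{Technical Lemmas}

\begin{lem}\label{lem:flat}
If $\eta$ is small enough, the following hold whenever $U=B(x_0,R)$ and $\Phi$ satisfy \eqref{flat}.
\begin{enumerate}
\item[(a)] $|J\vp(y)|_R\simeq\|\vp\|$ for $\vp\in\Phi$ and $y\in U$.
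\item[(b)] If $B=B(y,r)\subset U$ and $r\le R$, then $e_B(\vp)+[\vp]_B\lesssim|J\vp(y)|_r$ for $\vp\in\Phi$.
\item[(c)] If $\Phi\ne0$, each such $B$ contains a ball $B'$ of radius $cr$ with the following property: every ball centered in $B'$ and of radius at most $cr$ is light.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{lem:morrey} gives $[\vp]_U\lesssim\|\vp\|$ and $\|\vp\|\le C(|J\vp(y)|_R+\eta\|\vp\|)$. Fix $\eta\le1/(2C)$ to obtain (a). By \eqref{subball}, (a) and \eqref{scale},
\[
e_B(\vp)\lesssim(R/r)^{Q/p}\|\vp\|\lesssim(r/R)^{1-Q/p}|J\vp(y)|_r.
\]
Together with Lemma \ref{lem:morrey}, this proves (b).

For (c), choose $\vp\in\Phi$ with $|J\vp(y)|_r=1$, and put $u_I=r^{|I|-m}X_I\vp$ for $|I|<m$. By (b), (G1) and (G2),
\begin{equation}\label{holder}
\osc_{B(y',tr)}u_I\lesssim t^{1-Q/p}\qquad(y'\in\tfrac12B,\ 0<t\le\tfrac12).
\end{equation}
Some word satisfies $|u_I(y)|\ge D^{-1/2}$. We shorten it one letter at a time.

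Suppose that $X_I=X_iX_{I'}$ and that $|u_I(y')|\ge a>0$ at a point $y'\in\frac12B$. Follow the integral curve of $X_i$ from $y'$ for time $tr$, where $t\le1/(4m)$ is small in terms of $a$. By \eqref{holder}, $u_I$ keeps its sign along this curve and has modulus at least $a/2$. The functions $u_{I'}$ and $X_iu_{I'}=r^{-1}u_I$ are continuous, so we may integrate along the curve. Hence $|u_{I'}|\ge at/4$ at one of its endpoints.

After at most $m-1$ steps we reach $y'\in\frac14B$ with $|\vp(y')|\gtrsim r^m$. By \eqref{holder}, $|\vp|\gtrsim r^m$ on $B(y',tr)$ for a small controlled $t$. Since $e_B(\vp)\lesssim1$, it follows that $\mu(B(y',tr))\lesssim r^{-mp}|B|$. A ball $B''$ of radius $s\le tr/2$ centered in $B(y',tr/2)$ therefore satisfies
\[
s^{mp}\mu(B'')/|B''|\le C(s/r)^{mp-Q}.
\]
The right side is at most $1$ when $s\le cr$. Take $B'=B(y',cr)$, with $c\le t/2$.
\end{proof}

On a ball that is not $(k+1)$-flat, the data determine the jet of a good solution modulo $\Phi$.

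\begin{lem}\label{lem:jet}
There is a controlled $c_0\in(0,1)$ with the following property. Let $U=B(x_0,R)$ be $k$-flat, with space $\Phi$. Let $K=B(z,s)\subset U$, with $s\le c_0R$, fail to be $(k+1)$-flat. Then there is a linear map $\xi_K:L^p(K,d\mu)\to\R^D$ such that for all $f\in L^p(U,d\mu)$ and $F\in W^{m,p}(U)$, some $\vp_K\in\Phi$ satisfies
\begin{align}
\|\vp_K\|&\lesssim e_U(F,f)+[F]_U,\label{jet1}\\
|\xi_K(f)-J(F+\vp_K)(z)|_s&\lesssim e_K(F,f)+e_K(\vp_K).\label{jet2}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: the undetermined directions.} Let $L\xi$ be the linear minimizer of $e_K(H)+|JH(z)-\xi|_s$. By Lemma \ref{lem:linear}(a), there is a Euclidean seminorm $N$ on $\R^D$ such that
\[
e_K(L\xi)+|JL\xi(z)-\xi|_s\le N(\xi),\qquad N(JH(z))\lesssim e_K(H)
\]
for all $\xi$ and all $H\in W^{m,p}(K)$. Diagonalize $N^2$ with respect to $|\cdot|_s$. Let $\Sigma$ be the span of the eigenvectors on which $N\le\frac\eta2|\cdot|_s$.

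For $\xi\in\Sigma$ we have $|JL\xi(z)|_s\ge\frac12|\xi|_s$, and so $e_K(L\xi)\le\eta|JL\xi(z)|_s$. Thus $K$ is $(\dim\Sigma)$-flat, which forces $\dim\Sigma\le k$. If $\pi$ is the $|\cdot|_s$-orthogonal projection onto $\Sigma$, then
\begin{equation}\label{determined}
|(1-\pi)JH(z)|_s\le\tfrac2\eta N(JH(z))\lesssim e_K(H)\qquad(H\in W^{m,p}(K)).
\end{equation}

\emph{Step 2: comparison of $\Sigma$ with $\Phi$.} For $\vp\in\Phi$, \eqref{scale}, \eqref{determined} and \eqref{subball} give
\[
|(1-\pi)J\vp(z)|_R\lesssim(s/R)\,e_K(\vp)\lesssim c_0^{1-Q/p}\|\vp\|.
\]
Fix $c_0$ so small that, by Lemma \ref{lem:flat}(a),
\begin{equation}\label{onto}
\|\vp\|\lesssim|\pi J\vp(z)|_R\qquad(\vp\in\Phi).
\end{equation}
Since $\dim\Sigma\le k=\dim\Phi$, the map $\vp\mapsto\pi J\vp(z)$ takes $\Phi$ onto $\Sigma$.

\emph{Step 3: definition of $\xi_K$.} By \eqref{determined}, $(1-\pi)JH(z)$ is a bounded linear function of the pair $(\nabla^mH,H)\in L^p(K;\R^{n^m})\oplus L^p(K,d\mu)$. Extend it to a map $\lambda$ on the whole direct sum, by applying the Hahn--Banach theorem in $|\cdot|_s$-orthonormal coordinates. Then
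\[
\lambda(0,f)=(1-\pi)JF(z)+\delta,\qquad\delta=-\lambda(\nabla^mF,F-f),\qquad|\delta|_s\lesssim e_K(F,f).
\]
By \eqref{scale} and \eqref{subball}, also $|\delta|_R\lesssim e_U(F,f)$.

Let $\pi'$ be the $|\cdot|_R$-orthogonal projection onto $\Sigma$, and put $\xi_K(f)=(1-\pi')\lambda(0,f)$. Then
\[
\xi_K(f)=JF(z)+\delta+\sigma,\qquad\sigma=-\pi'(JF(z)+\delta)\in\Sigma.
\]
Choose $\vp_K\in\Phi$ with $\pi J\vp_K(z)=\sigma$. Now \eqref{onto} gives \eqref{jet1}. The vector on the left of \eqref{jet2} equals $\delta-(1-\pi)J\vp_K(z)$, so \eqref{determined} gives \eqref{jet2}.
\end{proof}

\subsection{The Inductive Hypothesis}

Fix $0\le k\le D$, and assume the Main Lemma for $k+1$. Put $A'=A_{k+1}$ and $\Lambda=8A'$. Let $A_k$ be the least power of $2$ exceeding $\max\{8\Lambda,2A'/c_0\}$. Through Section \ref{sec:ml}, we fix
\[
B_0=B(x_0,r_0),\qquad R=A_kr_0,\qquad U=B(x_0,R),
\]
and assume that $U$ is $k$-flat, with space $\Phi$. We must show that $(B_0,U)$ is solvable.

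Call a ball \emph{OK} if it is light or $(k+1)$-flat. Lemma \ref{lem:light} and the inductive hypothesis give:
\begin{equation}\label{ih}
\text{if $A'B$ is OK, then $(B,A'B)$ is solvable.}
\end{equation}
If $2A'B_0$ is OK, we are done. We therefore assume that it is not.

\section{The Calder\'on--Zygmund Decomposition}

\subsection{Keystone Balls}

Call a ball \emph{bad} if it is not OK, its center lies in $B_0$, and its radius has the form $2^ir_0\le2A'r_0$ with $i\in\mathbb Z$. Thus $2A'B_0$ is bad. Because $\mu$ is finite and $mp>Q$, (G1) shows that all sufficiently small balls centered in $B_0$ are light. So bad balls have only finitely many radii.

Go through these radii in increasing order. For each, select a maximal family of bad balls of that radius that are disjoint from one another and from all balls already selected. The result is a finite nonempty family $\K$ of disjoint \emph{keystone balls} $K=B(z_K,s_K)\subset U$. Lemma \ref{lem:jet} applies to each of them. Every bad ball meets a keystone ball of no larger radius. Hence the positive $1$-Lipschitz function
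\[
\rho(x)=\min_{K\in\K}\big(s_K+d(x,z_K)\big)
\]
satisfies
\begin{equation}\label{rho}
\rho(x)\le3r\qquad\text{if $B(x,r)$ is bad.}
\end{equation}

\subsection{Nodes and Partitions of Unity}

For $j\ge1$, choose a maximal $2^{-j}r_0$-separated subset of $B_0$. For $j=0$, use $\{x_0\}$. A \emph{node} $v$ consists of a level $j$ and a point $x_v$ of the $j$-th set. We write
\[
r_v=2^{-j}r_0,\qquad B_v=B(x_v,2r_v),\qquad\widehat B_v=B(x_v,4\Lambda r_v)\subset U.
\]
The node of level $0$ is denoted by $o$. On each level, let $\{\theta_v\}$ be the partition of unity \eqref{pou} on $B_0$.

\begin{itemize}
\item A node $v$ is \emph{active} if $\rho(x_v)\le\Lambda r_v$.
\item A pair $(v,w)$ is an \emph{edge} if $v$ is active, $r_w=r_v/2$, and $B_v\cap B_w\ne\emptyset$.
\item A node $w$ is \emph{terminal} if it is not active and $(v,w)$ is an edge for some $v$.
\end{itemize}
There are finitely many active nodes, and $o$ is one of them by \eqref{rho}. For terminal $w$, put
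\[
\Theta_w=\theta_w\sum_{v:\,(v,w)\text{ edge}}\theta_v.
\]

\begin{lem}\label{lem:cz}
\begin{enumerate}
\item[(a)] If $w$ is terminal, then $\Lambda r_w<\rho(x_w)\le3\Lambda r_w$ and $A'B_w$ is OK. The balls $A'B_w$, for $w$ terminal, have bounded overlap.
\item[(b)] For any numbers $c_v$,
\begin{equation}\label{tel}
\sum_{(v,w)\text{ edge}}\theta_v\theta_w\,(c_w-c_v)=\sum_{w\text{ terminal}}\Theta_wc_w-c_o\qquad\text{on }B_0.
\end{equation}
In particular, $\sum_w\Theta_w=1$ on $B_0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $r_v=2r_w$ and $B_v$ meets $B_w$, then
\begin{equation}\label{lip}
|\rho(x_v)-\rho(x_w)|\le6r_w\le\Lambda r_w.
\end{equation}
This gives the inequalities in (a). If $A'B_w$ were not OK, it would be bad, and \eqref{rho} would give $\rho(x_w)\le6A'r_w$. Then $w$ would be active. The radius of $A'B_w$ is $\Lambda r_w/4$, so $\rho\simeq r_w$ on this ball. A given point therefore lies in such balls from boundedly many levels, and in boundedly many from each level.

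For (b), note that $\sum_w\theta_v\theta_w=\theta_v$ for active $v$, the sum being over edges. If $w\ne o$ is active, \eqref{lip} shows that every $v$ on the preceding level with $B_v\cap B_w\neq\emptyset$ is active. Hence $\sum_v\theta_v\theta_w=\theta_w$. So the coefficient of $c_v$ on the left of \eqref{tel} vanishes for every active $v\ne o$. The remaining coefficients are as stated.
\end{proof}

Define the \emph{links} and a set $\V$ of nodes as follows.
\begin{itemize}
\item If $k\ge1$, the links are the edges, and $\V$ consists of all active and terminal nodes.
\item If $k=0$, the links are the pairs $(v,w)$ of terminal nodes with $B_v\cap B_w\ne\emptyset$, and $\V$ consists of the terminal nodes.
\end{itemize}
In the second case, Lemma \ref{lem:cz}(a) gives $(\Lambda-2)r_w<(3\Lambda+2)r_v$, and likewise with $v$ and $w$ exchanged. So in both cases, every link satisfies
\begin{equation}\label{link}
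r_v/4\le r_w\le4r_v,\qquad B_w\subset\widehat B_v,
\end{equation}
and each node belongs to boundedly many links.

\begin{lem}[Sparseness]\label{lem:sparse}
For $g\in L^p(U)$ and $c_v\ge0$,
\begin{equation}\label{sparse}
\sum_{v\in\V}|B_v|\,\av{g}_{q,\widehat B_v}^p\lesssim\int_U|g|^p\,dx,\qquad
\Big\|\sum_{v\in\V}c_v1_{B_v}\Big\|_{L^p}^p\lesssim\sum_{v\in\V}|B_v|\,c_v^p.
\end{equation}
\end{lem}

\begin{proof}
We first find sets $S_v\subset B_v$ with $|S_v|\gtrsim|B_v|$ on which $\rho\simeq r_v$. If $k=0$, take $S_v=B_v$. If $k\ge1$, let $B'\subset B_v$ be the ball given by Lemma \ref{lem:flat}(c), of radius $s\simeq r_v$, and take $S_v=\frac12B'$. If $\rho(x)\le s/2$ for some $x\in S_v$, then some keystone ball has its center in $B'$ and radius at most $s$. It would be light, which is impossible. Thus $s/2<\rho\le(3\Lambda+2)r_v$ on $S_v$.

As in Lemma \ref{lem:cz}(a), the sets $S_v$ have bounded overlap. So the first sum in \eqref{sparse} is at most $C\int(\mathcal M(|g|^q1_U))^{p/q}$, and the maximal theorem applies. For $h\ge0$,
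\[
\sum_vc_v\int_{B_v}h\lesssim\sum_vc_v\int_{S_v}\mathcal Mh\lesssim\Big(\sum_v|B_v|\,c_v^p\Big)^{1/p}\|h\|_{L^{p/(p-1)}}.
\]
The second inequality follows by duality.
\end{proof}

\begin{lem}\label{lem:kappa}
To each active or terminal node $v$ we can assign a keystone ball $\kappa(v)\subset\widehat B_v$, of radius at most $4\Lambda r_v$, so that the links $(v,w)$ give rise to at most $C\cdot\#\K$ distinct pairs $(\kappa(v),\kappa(w))$.
\end{lem}

\begin{proof}
Choose sets $Z_0\subset Z_1\subset\cdots$ such that $Z_j$ is a maximal $2^{-j}r_0$-separated subset of $\{z_K:K\in\K\}$. Let $v$ have level $j$, and let $K'$ attain the minimum defining $\rho(x_v)$. Take for $\kappa(v)$ a ball $K\in\K$ with $z_K\in Z_j$ and $d(z_K,z_{K'})<r_v$. If $K\ne K'$, then $s_K<r_v$, since the two balls are disjoint. In either case,
\[
s_K+d(x_v,z_K)\le\rho(x_v)+2r_v\le4\Lambda r_v.
\]

For a link $(v,w)$, let $j$ be the larger of the two levels. The centers $z,z'$ of $\kappa(v),\kappa(w)$ lie in $Z_j$, and $d(z,z')\lesssim2^{-j}r_0$. Let $i\le j$ be the least index with $z,z'\in Z_i$. One of the two points, say $z'$, first appears in $Z_i$. So $z'$ determines $i$, and there are boundedly many choices for $z\in Z_i\cap B(z',C2^{-i}r_0)$.
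\end{proof}

\section{Construction of the Operator}

Let $f\in L^p(U,d\mu)$. Each function defined in this section depends linearly on $f$.

\medskip\noindent\textbf{Spreading the keystone jets.} For an active or terminal node $v$, with $K=\kappa(v)$, let $H_v\in W^{m,q}(\widehat B_v)$ be the linear minimizer of
\begin{equation}\label{Hdef}
\av{\nabla^mH}_{q,\widehat B_v}+|JH(z_K)-\xi_K(f)|_{r_v}.
\end{equation}

\noindent\textbf{Local solutions.} For terminal $w$, let $T_w$ and $M_w$ be the map and seminorm provided by \eqref{ih} for the pair $(B_w,A'B_w)$. Let $P_w\in W^{m,p}(B_w)$ be the linear minimizer of
\begin{equation}\label{Pdef}
e_{B_w}(P)+|JP(x_w)-J(H_w-T_wf)(x_w)|_{r_w},
\end{equation}
and put $G_w=T_wf+P_w$.

\medskip\noindent\textbf{Corrections.} For a link $(v,w)$, let $\vp_{vw}$ be the element of $\Phi$ whose jet at $x_w$ is the $|\cdot|_{r_w}$-orthogonal projection of $J(H_w-H_v)(x_w)$ onto $\{J\vp(x_w):\vp\in\Phi\}$. It is unique by Lemma \ref{lem:flat}(a).

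\medskip
We define
\begin{equation}\label{Tdef}
Tf=\sum_{w\text{ terminal}}\Theta_wG_w-\sum_{(v,w)\text{ link}}\theta_v\theta_w\,\vp_{vw}\in W^{m,p}(B_0).
\end{equation}
When $k=0$, the second sum vanishes.

To define $M$, fix an orthonormal basis $\vp^1,\dots,\vp^k$ of $\Phi$, and consider the measure
\[
d\omega=\sum_{i=1}^k\big(|\nabla^m\vp^i|^p\,dx+|\vp^i|^p\,d\mu\big)
\]
on $U$. By \eqref{flat}, $\omega(U)\lesssim|U|$. Set
\begin{align*}
\alpha_w&=e_{B_w}(P_w)+|J(G_w-H_w)(x_w)|_{r_w}+\av{\nabla^mH_w}_{q,\widehat B_w},\\
\beta_{vw}&=[H_w-H_v-\vp_{vw}]_{B_w},\\
\gamma_v&=\sup_{y\in B_v}|JH_v(y)|_R,
\end{align*}
and
\begin{equation}\label{Mdef}
\begin{split}
M(f)^p={}&\sum_{w\text{ terminal}}\big(M_w(f)^p+|B_w|\,\alpha_w^p+\omega(B_w)\,\gamma_w^p\big)\\
&+\sum_{(v,w)\text{ link}}|B_w|\,\beta_{vw}^p+\omega(U)\,\gamma_o^p .
\end{split}
\end{equation}

\section{Proof of the Main Lemma for $k$}\label{sec:ml}

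We verify the three hypotheses of Lemma \ref{lem:anchor} for $T$ and $M$. Below, $\sum_w$ runs over terminal nodes and $\sum_{v,w}$ over links.

\begin{lem}\label{lem:S1}
$\E_{B_0}(Tf,f)\lesssim M(f)$.
\end{lem}

\begin{proof}
Put $\tilde\alpha_w=\alpha_w+|B_w|^{-1/p}M_w(f)$. Property (S1) of $T_w$, and Lemma \ref{lem:morrey} with $t=q$, give
\begin{equation}\label{Gw}
e_{B_w}(G_w,f)+[G_w-H_w]_{B_w}\lesssim\tilde\alpha_w.
\end{equation}
For $y\in B_0$, let $b_y=\sum_{v,w}\theta_v(y)\theta_w(y)\vp_{vw}$, an element of $\Phi$. Then
\begin{align}
(Tf-f)(y)&=\sum_w\Theta_w(y)(G_w-f)(y)-b_y(y),\label{val}\\
X_ITf(y)&=\sum_w\Theta_w(y)X_IG_w(y)-(X_Ib_y)(y)+\sum_{I',I''}\mathcal R_{I',I''}(y)\label{der}
\end{align}
for $|I|=m$. The last sum is over the splittings of $I$ into complementary subwords with $I'$ nonempty, and
\[
\mathcal R_{I',I''}=\sum_wX_{I'}\Theta_w\cdot X_{I''}G_w-\sum_{v,w}X_{I'}(\theta_v\theta_w)\cdot X_{I''}\vp_{vw}.
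\]
By \eqref{Gw}, the first terms on the right of \eqref{val} and \eqref{der} contribute at most $CM(f)$ to $\E_{B_0}(Tf,f)$.

\emph{The terms $\mathcal R_{I',I''}$.} Suppose $k\ge1$. Apply $X_{I'}$ to \eqref{tel} and evaluate at $y$. Then choose $c_v=X_{I''}H_v(y)$ if $y\in B_v$, and $c_v=0$ otherwise. Adding the resulting identity to the definition of $\mathcal R_{I',I''}$, we obtain
\[
\mathcal R_{I',I''}=\sum_wX_{I'}\Theta_w\cdot X_{I''}(G_w-H_w)+\sum_{v,w}X_{I'}(\theta_v\theta_w)\cdot X_{I''}(H_w-H_v-\vp_{vw}).
\]
If $k=0$, choose a terminal $v$ with $y\in B_v$. Since $\sum_wX_{I'}\Theta_w=0$,
\[
\mathcal R_{I',I''}(y)=\sum_wX_{I'}\Theta_w(y)\cdot X_{I''}\big((G_w-H_w)+(H_w-H_v)\big)(y).
\]
In both cases, \eqref{pou}, \eqref{Gw} and $|I'|+|I''|=m$ give
\[
|\mathcal R_{I',I''}|\lesssim\sum_w\tilde\alpha_w1_{B_w}+\sum_{v,w}\beta_{vw}1_{B_w}.
\]
By Lemma \ref{lem:sparse}, the right side has $L^p$ norm at most $CM(f)$.

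\emph{The terms involving $b_y$.} These occur only for $k\ge1$. Use \eqref{tel} with $c_v=JH_v(y)$ to write
\[
Jb_y(y)=\sum_w\Theta_w(y)JH_w(y)-JH_o(y)-\sum_{v,w}\theta_v(y)\theta_w(y)J(H_w-H_v-\vp_{vw})(y).
\]
By Lemma \ref{lem:flat}(a) and \eqref{scale},
\[
\|b_y\|\lesssim\sum_w\Theta_w(y)\gamma_w+\gamma_o+\sum_{v,w}\theta_v(y)\theta_w(y)\frac{r_w}{R}\beta_{vw}.
\]
By \eqref{Mdef} and (G1), $\beta_{vw}\lesssim(R/r_w)^{Q/p}|U|^{-1/p}M(f)$. The products $\theta_v\theta_w$ with $w$ on a given level have sum at most $1$. Since $p>Q$, the last sum is dominated by a geometric series, and is at most $C|U|^{-1/p}M(f)$. Therefore
\[
\int_{B_0}|(\nabla^mb_y)(y)|^p\,dy+\int_{B_0}|b_y(y)|^p\,d\mu(y)\lesssim\int_{B_0}\|b_y\|^p\,d\omega(y)\lesssim M(f)^p.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:S2}
$M(f)\lesssim\E_U(F,f)+|U|^{1/p}[F]_U$ for all $F\in W^{m,p}(U)$.
\end{lem}

\begin{proof}
Let $\tau=e_U(F,f)+[F]_U$. We must show that $M(f)^p\lesssim\tau^p|U|$. On $U$, define
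\[
g=|\nabla^mF|+\tau\sum_i|\nabla^m\vp^i|,\qquad d\nu=g^p\,dx+|F-f|^p\,d\mu+\tau^p\,d\omega.
\]
Then $\nu(U)\lesssim\tau^p|U|$. For $K\in\K$, let $\vp_K$ be given by Lemma \ref{lem:jet}. Since $\|\vp_K\|\lesssim\tau$, for every ball $B\subset U$ we have
\begin{equation}\label{nu}
|\nabla^m(F+\vp_K)|\lesssim g,\qquad\E_B(F,f)^p+\E_B(\vp_K,0)^p\lesssim\nu(B).
\end{equation}

For $v\in\V$, with $K=\kappa(v)$, put
\[
a_v=\av{g}_{q,\widehat B_v}+\frac{s_K}{r_v}\Big(\frac{\nu(K)}{|K|}\Big)^{1/p}.
\]
For a given $K$, each level has boundedly many nodes with $\kappa(v)=K$, and all of them satisfy $r_v\gtrsim s_K$. The keystone balls are disjoint. So Lemma \ref{lem:sparse} and (G1) give
\begin{equation}\label{suma}
\sum_{v\in\V}|B_v|\,a_v^p\lesssim\int_Ug^p\,dx+\sum_{K\in\K}\nu(K)\sum_{\kappa(v)=K}\Big(\frac{s_K}{r_v}\Big)^{p-Q}\lesssim\tau^p|U|.
\end{equation}

By \eqref{jet2}, \eqref{scale} and \eqref{nu}, the expression \eqref{Hdef} is at most $Ca_v$ when $H=F+\vp_{\kappa(v)}$. The same is then true when $H=H_v$. Apply Lemma \ref{lem:morrey} to the difference of these two functions, to get
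\begin{equation}\label{Hclose}
\av{\nabla^mH_v}_{q,\widehat B_v}+[H_v-F-\vp_{\kappa(v)}]_{\widehat B_v}\lesssim a_v.
\end{equation}
We now estimate the terms of \eqref{Mdef}.

\emph{The terms $M_w$ and $\alpha_w$.} Property (S2) gives $M_w(f)^p\lesssim\nu(A'B_w)$. Test \eqref{Pdef} with $P=F+\vp_{\kappa(w)}-T_wf$. By (S1), \eqref{nu} and \eqref{Hclose},
\[
|B_w|\,\alpha_w^p\lesssim|B_w|\,a_w^p+\nu(A'B_w).
\]
Sum over $w$, using \eqref{suma} and Lemma \ref{lem:cz}(a).

\emph{The terms $\beta_{vw}$.} Put
\[
\Delta=(H_w-F-\vp_{\kappa(w)})-(H_v-F-\vp_{\kappa(v)}),\qquad\psi=\vp_{vw}-\vp_{\kappa(w)}+\vp_{\kappa(v)}\in\Phi.
\]
By \eqref{Hclose} and \eqref{link}, $[\Delta]_{B_w}\lesssim a_v+a_w$. By the definition of $\vp_{vw}$, the jet $J\psi(x_w)$ is an orthogonal projection of $J\Delta(x_w)$. Lemma \ref{lem:flat}(b) then gives $[\psi]_{B_w}\lesssim a_v+a_w$. Hence
\[
\beta_{vw}=[\Delta-\psi]_{B_w}\lesssim a_v+a_w,
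\]
and \eqref{suma} applies.

\emph{The terms $\gamma_v$.} We may assume $k\ge1$, since otherwise $\omega=0$. By \eqref{suma} and (G1), $a_v\lesssim(R/r_v)^{Q/p}\tau$. So \eqref{Hclose} and \eqref{scale} give
\[
\gamma_v\lesssim[F+\vp_{\kappa(v)}]_U+(r_v/R)\,a_v\lesssim\tau.
\]
Finally, $\sum_w\omega(B_w)\lesssim\omega(U)\lesssim|U|$.
\end{proof}

\begin{lem}\label{lem:S3}
If $\mu$ has finite support $E$, then $M$ is comparable to a $C$-economical seminorm on $\R^{E\cap U}$.
\end{lem}

\begin{proof}
Let $N=\#(E\cap U)$. Keystone balls are not light, so each meets $E$, and $\#\K\le N$. Call a terminal node $w$ \emph{occupied} if $A'B_w$ meets $E$. By Lemma \ref{lem:cz}(a),
\[
\sum_w\#(E\cap A'B_w)\lesssim N.
\]
So there are $O(N)$ occupied nodes, and the seminorms $M_w$ use $O(N)$ functionals in total. For occupied $w$, the quantity $\alpha_w$ is a seminorm of the vector
\[
\big(\xi_{\kappa(w)}(f),\,JT_wf(x_w)\big)\in\R^{2D}.
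\]
For unoccupied $w$, both $T_w$ and $M_w$ vanish.

Each remaining term of \eqref{Mdef} is the $p$-th power of a seminorm of $(\xi_K(f),\xi_{K'}(f))$, where either $K=K'$ or the pair $(K,K')$ comes from a link. Group these terms according to the pair. By Lemma \ref{lem:kappa} there are $O(N)$ groups, and each group sums to the $p$-th power of a seminorm on $\R^{2D}$. Lemma \ref{lem:linear}(a) replaces each group, and each occupied $\alpha_w$, by $2D$ functionals.

Let $\Omega$ consist of the coordinates of the $\xi_K(f)$, the coordinates of $JT_wf(x_w)$ for occupied $w$, and the families belonging to the $M_w$. The balls $K$ and $A'B_w$ have bounded overlap, so each value $f(x)$ enters boundedly many members of $\Omega$.
\end{proof}

By Lemmas \ref{lem:S1}--\ref{lem:S3} and Lemma \ref{lem:anchor}, the pair $(B_0,U)$ is solvable. The induction has $D+1$ steps, so all constants remain controlled. This proves Lemma \ref{lem:main}.

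\section{Proofs of the Main Theorems}\label{sec:main}

Fix $x_*\in\M$. Write $\|f\|_\mu$ for $\|f\|_{\X+L^p(d\mu)}$, and $\|F\|_{\X;B}$ for the seminorm of $\X$ with the integrals taken over $B$.

\begin{lem}\label{lem:finite}
Let $B$ be a ball, and let $\mu$ be a finite measure with $\mu(\M\setminus B)=0$. There are a linear map $T:L^p(d\mu)\to W^{m,p}(B)$ and a seminorm $M$ such that
\begin{equation}\label{finite}
\|Tf\|_{\X;B}+\|Tf-f\|_{L^p(d\mu)}\lesssim M(f)\lesssim\|f\|_\mu.
\end{equation}
If $\mu$ has finite support, $M$ can be taken $C$-economical.
\end{lem}

\begin{proof}
For $\X=L^{m,p}$, this is the Main Lemma for $k=0$.

For $\X=W^{m,p}$, take a maximal $1$-separated set $\{x_l\}$ in $\M$. Let $B_l=B(x_l,2)$, and let $\{\theta_l\}$ be as in \eqref{pou}. The Main Lemma gives $T_l$ and $M_l$ for the pair $(B_l,A_0B_l)$. Let $P_l$ be the linear minimizer of $e_{B_l}(P)+|JP(x_l)+JT_lf(x_l)|_1$, and let $\alpha_l$ be the value of this expression at $P_l$. Put $G_l=T_lf+P_l$ and
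\[
Tf=\sum_l\theta_lG_l,\qquad M(f)^p=\sum_l\big(M_l(f)^p+|B_l|\,\alpha_l^p\big).
\]
Lemma \ref{lem:morrey} gives $e_{B_l}(G_l,f)+[G_l]_{B_l}\lesssim\alpha_l+|B_l|^{-1/p}M_l(f)$. The first inequality in \eqref{finite} follows by the Leibniz rule.

Given $F\in\X$, test the definition of $P_l$ with $P=F-T_lf$. By (G2), $|B_l|\,|JF(x_l)|_1^p\lesssim\|F\|_{\X;B_l}^p$. Hence
\[
M_l(f)^p+|B_l|\,\alpha_l^p\lesssim\E_{A_0B_l}(F,f)^p+\|F\|_{\X;B_l}^p.
\]
The balls $A_0B_l$ have bounded overlap, so the second inequality follows. The last assertion is proved as in Lemma \ref{lem:S3}, since $\alpha_l$ is a seminorm of $JT_lf(x_l)$ and vanishes when $\mu(A_0B_l)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Let $B^i=B(x_*,i)$. Choose finite measures $\mu_i$ increasing to $\mu$, with $\mu_i(\M\setminus B^i)=0$. Let $T_i$ and $M_i$ be given by Lemma \ref{lem:finite}. If $\|f\|_\mu<\infty$, then $f\in L^p(d\mu_i)$ and
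\begin{equation}\label{seq}
\|T_if\|_{\X;B^i}+\|T_if-f\|_{L^p(d\mu_i)}\lesssim M_i(f)\lesssim\|f\|_\mu.
\end{equation}

Let $Z$ be the space of $H\in\X$ with $\|H\|_\X=0$ and $H=0$ $\mu$-almost everywhere. By Lemma \ref{lem:morrey}, an element of $Z$ is determined by its jet at $x_*$. Subtract from $T_if$ an element of $Z$, linear in $f$, to make $JT_if(x_*)$ orthogonal to $\{JH(x_*):H\in Z\}$. This does not affect \eqref{seq}.

We claim that $t_i=|JT_if(x_*)|_1$ is bounded. Otherwise $t_i\to\infty$ along a subsequence. By Lemma \ref{lem:morrey}, a further subsequence of $T_if/t_i$ converges weakly in $W^{m,p}$ of every ball to a function $H$. The jet $JH(x_*)$ is a unit vector orthogonal to the jets of $Z$. On the other hand, \eqref{seq} and weak lower semicontinuity give $\|H\|_\X=0$ and $\|H\|_{L^p(d\mu_l)}=0$ for every $l$. So $H\in Z$, a contradiction.

Thus, on each ball $B$, the sequence $T_if$ is eventually defined and bounded in the reflexive space $W^{m,p}(B)$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$, and let $Tf$ be the weak limit along $\mathcal U$. Then $T$ is linear. Weak lower semicontinuity on each $B^l$ with the measure $\mu_l$, followed by monotone convergence in $l$, gives
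\begin{equation}\label{limit}
\|Tf\|_\X+\|Tf-f\|_{L^p(d\mu)}\lesssim\lim_{\mathcal U}M_i(f)\lesssim\|f\|_\mu.
\end{equation}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:ext} and \ref{thm:formula}]
Let $E_0$ be a countable dense subset of $E$, and let $\mu$ give infinite mass to each point of $E_0$ and no mass to $\M\setminus E_0$. This is a countable sum of point masses. Each $f\in\X(E)$ is continuous on $E$. So for $F\in\X$, the quantity $\|F-f\|_{L^p(d\mu)}$ is zero if $F|_E=f$, and infinite otherwise. Hence $\|f\|_\mu=\|f\|_{\X(E)}$, and Theorem \ref{thm:sum} yields Theorem \ref{thm:ext}.

Now let $E$ be finite. The seminorms $M_i$ above are $C$-economical on $\R^E$, and $M_i\lesssim\|\cdot\|_{\X(E)}$. They therefore descend to uniformly Lipschitz functions on the finite-dimensional normed space $\R^E/\ker\|\cdot\|_{\X(E)}$. On its unit sphere they converge uniformly along $\mathcal U$, and by \eqref{limit} the limit is at least $c$. So a single $M_i$ is at least $c/2$ on that sphere. This proves Theorem \ref{thm:formula}.
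\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
The function $Q(x)$ is upper semicontinuous. Choose an open set $O'\Subset O$ containing $Y$ on which $Q(x)<p$. Take $\chi_1,\chi_2,\chi_3\in C_c^\infty(O')$ with $\chi_1=1$ near $Y$, and $\chi_{i+1}=1$ near the support of $\chi_i$. Regard $O'$ as a subset of a large torus $\M$, equipped with the vector fields $\chi_3X_i$ and $(1-\chi_2)\partial_j$. These satisfy H\"ormander's condition, with homogeneous dimension less than $p$.

Multiplication by $\chi_1$ is bounded from $W^{m,p}(O)$ to $W^{m,p}(\M)$, and also in the opposite direction. It does not change values on $E$. If $T$ is given by Theorem \ref{thm:ext} on $\M$, then $f\mapsto\chi_1Tf$ is the required operator.
\end{proof}

\end{document}
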